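\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\tp}{{\mathsf T}}

\title{Constructions of Hadamard matrices of order $2^t v$\\ with $t=O(\log\log v)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every sufficiently large integer $v$, there is a Hadamard matrix of order $2^t v$ whenever $t\geqslant 250\log_2\log_2 v$.
The bounds for general $v$ obtained since Seberry's theorem of 1976 have been linear in $\log v$.
Our matrices come from complete complementary codes, for which we give a rule for adding lengths and a rule, based on mutually unbiased bases, for multiplying many lengths at once.
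The same bound, up to a constant factor, holds for weighing matrices and for orthogonal designs in a bounded number of variables.
\end{abstract}

\section{Introduction}

\subsection{Background}

A \textbf{weighing matrix} $W(n,w)$ is an $n\times n$ matrix $W$ with entries in $\{0,\pm1\}$ such that $WW^\tp=wI$.
When $w=n$, it is called a \textbf{Hadamard matrix}.
These matrices are among the main sources of explicit designs.
A Hadamard matrix of order $n\geqslant 8$ gives a $3$-$(n,n/2,n/4-1)$ design, and Greaves and Suda~\cite{GS} obtain further $2$-designs and $3$-designs from the principal minors of Hadamard and conference matrices.
Such constructions reach only as far as the supply of matrices.
Indeed, the first open problem of~\cite{GS} asks for the orders of skew-symmetric conference matrices, or equivalently, of skew Hadamard matrices.
The answer is unknown even when skewness is not required.

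\begin{question}[Hadamard conjecture]\label{q:had}
Is there a Hadamard matrix of order $4v$ for every positive integer $v$?
\end{question}

Progress for general $v$ is measured by the least integer $t(v)$ such that a Hadamard matrix of order $2^{t(v)}v$ exists.
Every larger exponent then works too, and the conjecture says that $t(v)\leqslant 2$.
Seberry~\cite{Seberry} proved that $t(v)\leqslant c\log_2 v+O(1)$ with $c=2$.
Using signed groups and Golay sequences, Craigen~\cite{Craigen} reduced the constant to $2/3$.
It was lowered to $3/8$ by Craigen, Holzmann, and Kharaghani~\cite{CHK}, to $1/5$ by Livinskyi~\cite{Liv}, and to $3/20$ by Du and Jiang~\cite{DJ}.
De Launey~\cite{dL} showed that any $c>0$ suffices for a set of odd $v$ of positive density.
In each of these results, the multiplier $2^t$ is a positive power of $v$.

\subsection{Main results and their consequences}

We reduce the multiplier to a power of $\log v$, for every $v$.

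\begin{theorem}[Synopsis of Theorem~\ref{thm:main}]\label{thm:intro}
Let $v$ be a sufficiently large integer.
Then there exists a Hadamard matrix of order $2^tv$ for every integer $t\geqslant 250\log_2\log_2 v$.
In particular, $t(v)=O(\log\log v)$.
\end{theorem}

We have not tried to optimise the constant.
With it replaced by $753$, we also obtain weighing matrices $W(2^tv,2^tw)$ for all $1\leqslant w\leqslant v$ (see Corollary~\ref{cor:od}).
Our matrices are not skew, so the problem of~\cite{GS} itself is not settled here.

The proof works with square matrices of $\pm1$-polynomials whose rows are orthogonal.
Such a matrix has an order $N$ and a length $n$, and it yields a Hadamard matrix of order $Nn$.
We need to keep $N$ small while making $n$ arbitrary, and we do so in three steps.
\begin{itemize}
\item A bounded number of lengths can be added at the cost of raising $N$ to a bounded power (Theorem~\ref{thm:sum}).
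\item As many as $\sqrt{2N}-1$ suitable odd lengths can be multiplied in a matrix of order only $4N$ (Theorem~\ref{thm:prod}). A Kronecker product of $k$ matrices would have order $N^k$.
\item Every large integer $n$ is a sum of boundedly many products of the required kind, with at most $\log_2 n$ factors of size $(\log n)^{O(1)}$ in each (Theorem~\ref{thm:add}).
\end{itemize}
The first step builds on Craigen's idea~\cite{Craigen} of placing complementary sequences symmetrically and attaching anticommuting matrices to them.
In his construction the cost is exponential in the number of sequences; here an entire matrix of sequences is treated as a single summand.
The second step is the main new ingredient.
The third is akin to the results of Balog and S\'ark\"ozy~\cite{BS} and Harper~\cite{Harper} on sums of smooth numbers.
Since our primes must lie in a prescribed progression, we prove it directly.

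\subsection{Organisation}

Sections~\ref{sec:sum} and~\ref{sec:prod} contain the rules for adding and multiplying lengths.
Section~\ref{sec:add} is devoted to the additive problem and can be read on its own.
We assemble these ingredients in Section~\ref{sec:main}, where we also derive the consequences for weighing matrices and designs.
Open problems are collected in Section~\ref{sec:open}.

\subsection{Notation}

We write $[k]=\{1,\dots,k\}$ and $e(x)=\exp(2\pi\sqrt{-1}\,x)$, and we denote by $\|x\|$ the distance from $x$ to the nearest integer.
A \textbf{matrix unit} is a matrix with one entry equal to $1$ and all others equal to $0$.
Put
\[
X=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad
Z=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad
Y=\begin{bmatrix}1&-1\\1&-1\end{bmatrix},\qquad
H_2=\begin{bmatrix}1&1\\1&-1\end{bmatrix}.
\]
For $m$ a power of $2$, the Kronecker power $H_m$ of $H_2$ of order $m$ is a symmetric Hadamard matrix.

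We consider finite sums $A=A(z)=\sum_j A_jz^j$, where $j\in\frac12\mathbb Z$ and the \textbf{coefficients} $A_j$ are real square matrices.
Set $A^*=\sum_jA_j^\tp z^{-j}$.
The \textbf{support} of $A$ is $\{j : A_j\neq O\}$.
We call $A$ \textbf{flat} if each nonzero coefficient has all of its entries in $\{\pm1\}$.

An \textbf{$(N,n)$-code} is a flat $N\times N$ matrix $A$ with support $\{0,1,\dots,n-1\}$ such that $AA^*=NnI$.
Since $A$ is square, it follows that $A^*A=NnI$.
These are the binary \emph{complete complementary codes} of Suehiro and Hatori~\cite{SH}.
Let $\nu(n)$ be the least power of $2$ for which a $(\nu(n),n)$-code exists.
Corollary~\ref{cor:small} shows that there is one.

\subsection{Preliminaries}

We begin with three standard facts about codes.

\begin{lemma}\label{lem:basic}
\mbox{}
\begin{enumerate}
\item If an $(N,n)$-code exists, then so does a Hadamard matrix of order $Nn$.
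\item If an $(N,n)$-code and an $(N',n')$-code exist, then so does an $(NN',nn')$-code.
\item A $(2,g)$-code exists whenever $g=2^a10^b$ with integers $a,b\geqslant0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $\sum_jA_j\otimes S^j$, where $S$ is the cyclic permutation matrix of order $n$.
For (2), take $A(z)\otimes A'(z^n)$.
For (3), Turyn~\cite{Turyn} showed that there is a Golay pair of length $g$, that is, polynomials $f_1,f_2$ of degree $g-1$ with coefficients $\pm1$ such that $f_1f_1^*+f_2f_2^*=2g$.
Take
\[
\begin{bmatrix}f_1&f_2\\-z^{g-1}f_2^*&z^{g-1}f_1^*\end{bmatrix}.\qedhere
\]
\end{proof}

As $H_2$ is a $(2,1)$-code, an $(N,n)$-code exists for every power of two $N\geqslant\nu(n)$.
We use this without further comment.

We also need two results from analytic number theory.
The first is the large sieve~\cite[Theorem~7.7]{IK}.

\begin{lemma}\label{lem:sieve}
Let $0<\delta\leqslant1/2$ and let $\theta_1,\dots,\theta_m$ be real numbers with $\|\theta_i-\theta_j\|\geqslant\delta$ for $i\ne j$.
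Then, for all complex numbers $b_1,\dots,b_V$,
\[
\sum_{i=1}^m\Big|\sum_{u=1}^V b_u\,e(u\theta_i)\Big|^2\leqslant(V+\delta^{-1})\sum_{u=1}^V|b_u|^2 .
\]
\end{lemma}

The second is a quantitative form of Linnik's theorem~\cite[Corollary~18.8]{IK}.
Here $\Lambda$ is the von Mangoldt function.

\begin{lemma}\label{lem:linnik}
There are absolute constants $c,a_0>0$ such that, for all sufficiently large $Q$ and all $x\geqslant Q^{a_0}$,
\[
\sum_{u\leqslant x,\ u\equiv1\ (\mathrm{mod}\ Q)}\Lambda(u)\geqslant c\,x\,Q^{-3/2}.
\]
\end{lemma}

\section{Adding lengths}\label{sec:sum}

In this section, we combine codes of the same order but of unrelated lengths.
As a first application, we show that $\nu(n)=n^{o(1)}$.

\subsection{Anticommuting codes}

We place the given codes on different tensor factors so that they anticommute.
This makes their coefficients sparse, and one constant matrix then restores flatness for all of them.

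\begin{lemma}\label{lem:anti}
Let $N$ be a power of $2$ and let $\varepsilon\in\{0,1\}$.
Suppose that an $(N,n_i)$-code exists for each $i\in[s]$.
Put $K=(2N)^{s+1}$, $\ell_i=2n_i$ for $i\in[s]$, $\ell_{s+1}=\varepsilon$, and $n=\ell_1+\dots+\ell_{s+1}$.
Then there are flat $K\times K$ matrices $D_1,\dots,D_{s+1}$ such that
\begin{enumerate}
\item the support of $D_i$ has size $\ell_i$, and these supports partition $\Omega=\{j-\frac{n-1}2 : j=0,\dots,n-1\}$;
\item $D_iD_i^*=K\ell_iI$ for each $i$;
\item $D_iD_j^*+D_jD_i^*=O$ for $i\neq j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\Omega$ is symmetric about $0$, has $n_1+\dots+n_s$ positive elements, and contains $0$ precisely when $\varepsilon=1$.
Split its positive elements into runs $\Omega_1,\dots,\Omega_s$ of consecutive elements with $|\Omega_i|=n_i$.
Multiply the $i$-th code by a power of $z$ to obtain a matrix $F_i$ with support $\Omega_i$.
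Define matrices of order $2N$ by
\[
B_i=Y\otimes F_i+Y^\tp\otimes F_i^*\quad(i\in[s]),\qquad B_{s+1}=\varepsilon H_{2N},\qquad E=X\otimes I_N .
\]
For $i\in[s]$, the two terms of $B_i$ have the disjoint supports $\Omega_i$ and $-\Omega_i$, so $B_i$ is flat.
We have
\[
Y^2=O,\qquad YY^\tp+Y^\tp Y=4I,\qquad XY=-YX .
\]
Hence $B_i^*=B_i$ and $B_i^2=2N\ell_iI$ for all $i\in[s+1]$, and $EB_i=-B_iE$ for all $i\in[s]$.

Now set
\[
C_i=E^{\otimes(i-1)}\otimes B_i\otimes I_{2N}^{\otimes(s+1-i)}\qquad(i\in[s+1]).
\]
Then $C_i^*=C_i$ and $C_i^2=2N\ell_iI$.
For $i<j$, the $i$-th tensor factors of $C_i$ and $C_j$ anticommute and all other corresponding factors commute.
Thus $C_iC_j=-C_jC_i$.

Index the rows and columns of each tensor factor by $G=\mathbb F_2^{\,a}$, where $2^a=2N$.
For $x,u\in G^{s+1}$, define
\[
W_{x,u}=\begin{cases}(-1)^{x_1\cdot u_1+\dots+x_s\cdot u_s}&\text{if }x_1+\dots+x_{s+1}=u_{s+1},\\0&\text{otherwise.}\end{cases}
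\]
Orthogonality of characters gives $W^\tp W=WW^\tp=(2N)^sI$.
Put $D_i=C_iW$.
Then $D_iD_j^*=(2N)^sC_iC_j$, which proves (2) and (3).

It remains to check that $D_i$ is flat with the same support as $B_i$.
Since $E$ is a permutation matrix, each row of a nonzero coefficient of $C_i$ has entries $\pm1$ on a set of the form
\[
\{x\in G^{s+1} : x_j=c_j\text{ for all }j\neq i\}
\]
and is zero elsewhere.
Each column of $W$ is nonzero at exactly one point of this set.
The product of the row and the column is therefore $\pm1$.
\end{proof}

\begin{theorem}\label{thm:sum}
Let $N$ be a power of $2$ and let $\varepsilon\in\{0,1\}$.
If an $(N,n_i)$-code exists for each $i\in[s]$, then there exists a $\big((2N)^{s+1},\ \varepsilon+2(n_1+\dots+n_s)\big)$-code.
\end{theorem}
\begin{proof}
With the notation of Lemma~\ref{lem:anti}, take $z^{(n-1)/2}(D_1+\dots+D_{s+1})$.
\end{proof}

\begin{example}
Apply Theorem~\ref{thm:sum} to the $(1,1)$-code $[1]$ with $s=\varepsilon=1$.
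We obtain a $(4,3)$-code, and hence a Hadamard matrix of order $12$.
\end{example}

\subsection{Codes of every length}

The next bound will be needed only for lengths that are polylogarithmic in the length we are aiming for.
Its proof uses a greedy expansion in two bases, as in~\cite{DJM}.

\begin{corollary}\label{cor:small}
For each $\delta>0$, there is a constant $c_\delta$ such that $\nu(n)\leqslant c_\delta n^\delta$ for all $n\geqslant1$.
\end{corollary}
\begin{proof}
We may assume that $n\geqslant2$.
Put $\theta=4^{-1/\delta}$.
Since $\log_210$ is irrational, its positive multiples are dense modulo $1$.
Hence there is an $x_0\geqslant1$ such that, for each $x\geqslant x_0$, the interval $[(1-\theta)x,x]$ contains an integer $2^a10^b$ with $a,b\geqslant0$.

Starting from $\lfloor n/2\rfloor$, subtract such integers until the remainder is less than $x_0$.
Each subtraction multiplies the remainder by at most $\theta$.
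Write what is left as a sum of ones.
This expresses $\lfloor n/2\rfloor$ as a sum of $s\leqslant\delta\log_4n+x_0+1$ integers of the form $2^a10^b$.
Lemma~\ref{lem:basic}(3) and Theorem~\ref{thm:sum} give $\nu(n)\leqslant4^{s+1}\leqslant4^{x_0+2}n^\delta$.
\end{proof}

\section{Multiplying lengths}\label{sec:prod}

The ordinary matrix product $A(z)A'(z^n)$ of two codes of order $N$ has orthogonal rows and still has order $N$, but it need not be flat, even after scaling.
In this section, we modify the factors so that a long product remains flat.

\subsection{Mutually unbiased bases}

Real orthogonal matrices $U,U'$ of order $M$ are called \textbf{unbiased} if every entry of $U'U^\tp$ equals $\pm M^{-1/2}$.
We recall a construction of Wocjan and Beth~\cite{WB}.

\begin{lemma}\label{lem:mub}
Let $M\geqslant4$ be a power of $4$.
Then there exist $\sqrt M+1$ pairwise unbiased orthogonal matrices of order $M$.
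\end{lemma}
\begin{proof}
Put $m=\sqrt M$ and index the coordinates of $\mathbb R^M$ by the points of the affine plane over $\mathbb F_m$.
Fix one of the $m+1$ parallel classes.
For each line in the class and each row of $m^{-1/2}H_m$, form the vector that equals this row on the line and is zero elsewhere.
These $M$ vectors are the rows of an orthogonal matrix.
Lines from different classes meet in exactly one point, so vectors from different classes have inner product $\pm1/m$.
\end{proof}

\subsection{Long products}

First we spread out the entries of a code so that only one of them occurs at each power of $z$.

\begin{lemma}\label{lem:serial}
Suppose that an $(N,m)$-code exists.
Then there is a $2N\times2N$ matrix $P$ with support $\{\pm1,\pm2,\dots,\pm N^2m\}$ such that $P^*=P$, $P^2=NmI$, and each nonzero coefficient of $P$ is a matrix unit up to sign.
\end{lemma}
\begin{proof}
Let $A$ be the code, with rows and columns indexed by $\{0,\dots,N-1\}$, and put
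\[
F=z\,\operatorname{diag}(1,z,\dots,z^{N-1})\;A(z^{N^2})\;\operatorname{diag}(1,z^N,\dots,z^{N(N-1)}).
\]
The $(r,c)$-entry of $A_j$ occurs in $F$ with the exponent $1+r+Nc+N^2j$.
These exponents run through $[N^2m]$, each occurring once.
Moreover, $FF^*=F^*F=NmI$.
Take $P=\left[\begin{smallmatrix}O&F\\F^*&O\end{smallmatrix}\right]$.
\end{proof}

We now fill the gap at $z^0$ with a term that acts as the identity on the space of $P$, and we write each factor in a basis of its own.

\begin{theorem}\label{thm:prod}
Let $M=2N$ be a power of $4$ and let $1\leqslant k\leqslant\sqrt M-1$.
Suppose that an $(N,m_i)$-code exists for each $i\in[k]$, and put $f_i=1+2N^2m_i$.
Then there exists a $(2M,f_1f_2\cdots f_k)$-code.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:mub}, there are pairwise unbiased orthogonal matrices $U_0,U_1,\dots,U_{k+1}$ of order $M$.
Let $P_i$ be obtained from the $i$-th code by Lemma~\ref{lem:serial}, and define
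\[
T_i=Z\otimes I_M+X\otimes\sqrt M\,U_i^\tp P_iU_i\qquad(i\in[k]).
\]
The support of $T_i$ consists of the $f_i$ integers $j$ with $|j|\leqslant(f_i-1)/2$.
Since $XZ=-ZX$, we have
\[
T_iT_i^*=T_i^2=(1+MNm_i)I=f_iI.
\]
Put $d_i=f_1\cdots f_{i-1}$, where $d_1=1$, and $f=f_1\cdots f_k$.
Consider
\[
A=(H_2\otimes\sqrt M\,U_0)\;T_1(z^{d_1})\,T_2(z^{d_2})\cdots T_k(z^{d_k})\;(I_2\otimes U_{k+1}^\tp).
\]
Then $AA^*=2MfI$.

The sums $j_1d_1+\dots+j_kd_k$ with $|j_i|\leqslant(f_i-1)/2$ run through the integers $j$ with $|j|\leqslant(f-1)/2$, each occurring once.
So each coefficient $A_j$ in this range arises from a single choice of one coefficient from each $T_i$.
Let $i_1<\dots<i_l$ be the indices $i$ for which $j_i\ne0$.
For $h\in[l]$, let the chosen coefficient of $P_{i_h}$ be $\pm E_h$, where $E_h$ is the matrix unit at position $(r_h,c_h)$.
Then $A_j=\pm(H_2R)\otimes\Gamma$, where $R$ is a product of copies of $X$ and $Z$, and
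\[
\Gamma=M^{(l+1)/2}\,U_0\,(U_{i_1}^\tp E_1U_{i_1})\cdots(U_{i_l}^\tp E_lU_{i_l})\,U_{k+1}^\tp .
\]
As $R$ is a signed permutation matrix, $H_2R$ has entries $\pm1$.
If $l\geqslant1$, then
\[
\Gamma_{a,b}=M^{(l+1)/2}\,(U_0U_{i_1}^\tp)_{a,r_1}\,(U_{i_1}U_{i_2}^\tp)_{c_1,r_2}\cdots(U_{i_l}U_{k+1}^\tp)_{c_l,b},
\]
and each of the $l+1$ matrix entries on the right equals $\pm M^{-1/2}$.
If $l=0$, then $\Gamma=\sqrt M\,U_0U_{k+1}^\tp$.
In both cases, $\Gamma$ has entries $\pm1$.
Therefore $z^{(f-1)/2}A$ is a $(2M,f)$-code.
\end{proof}

\section{Sums of products of primes}\label{sec:add}

The factors permitted in Theorem~\ref{thm:prod} are congruent to $1$ modulo $2N^2$.
We therefore need an additive result that asks nothing of its primes except that there are many of them in a short interval.

\begin{theorem}\label{thm:add}
Let $y$ be an integer exceeding a suitable absolute constant and let $k\geqslant22$.
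Let $\mathcal P_1,\dots,\mathcal P_k$ be disjoint sets of primes in $[y,2^{1/k}y]$, each of cardinality at least $y^{9/10}$.
Define the integer $r$ by $y^k\leqslant2^r<2y^k$.
Then every integer is congruent modulo $2^r$ to a sum of $60$ numbers of the form
\[
x\,p_1p_2\cdots p_k\qquad\text{with }x\in[y^6]\text{ and }p_i\in\mathcal P_i .
\]
\end{theorem}

For the rest of this section, we assume the hypotheses of Theorem~\ref{thm:add}.
Note that a product of $j\leqslant k$ of the primes lies in $[y^j,2y^j]$.
Choose $x\in[y^6]$ and $p_i\in\mathcal P_i$ independently and uniformly at random, and put
\[
P=p_1\cdots p_k,\qquad S(\alpha)=\mathbb E\,e(\alpha xP),\qquad T=y^{k+6}.
\]
Let $\alpha=a/2^r$ with $0<a<2^r$.
By Dirichlet's approximation theorem, we can fix coprime integers $b,q$ with $1\leqslant q\leqslant T^{1/2}$ and $|q\alpha-b|\leqslant T^{-1/2}$.
Set
\[
\beta=\alpha-b/q,\qquad R=R(\alpha)=\max(q,\ Tq|\beta|).
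\]
Thus
\begin{equation}\label{eq:R}
q\leqslant R\leqslant T^{1/2}\qquad\text{and}\qquad|\beta|\leqslant R/(qT).
\end{equation}
We estimate $S(\alpha)$ in two ranges of $R$.

\begin{lemma}\label{lem:major}
If $R\leqslant y^5$, then $|S(\alpha)|\leqslant y^{-1/2}$.
\end{lemma}
\begin{proof}
If $q=1$, then $R\geqslant T2^{-r}>y^6/2$, which is a contradiction.
So $2\leqslant q\leqslant y^5$.
At most five primes of size at least $y$ divide $q$, and the sets $\mathcal P_i$ are disjoint.
Hence $\gcd(P,q)>1$ with probability at most $5y^{-9/10}$.

Fix $P$ coprime to $q$.
By \eqref{eq:R}, we have $|\beta|P\leqslant2/(qy)$, and so $\|\alpha P\|\geqslant1/q-|\beta|P\geqslant1/(2q)$.
Summing a geometric series, we find that the average of $e(\alpha xP)$ over $x$ has modulus at most $q/y^6\leqslant1/y$.
Thus $|S(\alpha)|\leqslant6y^{-9/10}\leqslant y^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:minor}
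If $R>y^5$, then $|S(\alpha)|\leqslant R^{-1/20}$.
\end{lemma}
\begin{proof}
Write $R=y^\rho$ and put $j=\lfloor\rho/2\rfloor$ and $l=\lceil\rho\rceil$.
By \eqref{eq:R}, we have $5<\rho\leqslant(k+6)/2$, so $j+l\leqslant\frac34(k+6)+1\leqslant k$.
At most $\rho$ of the sets $\mathcal P_i$ contain a divisor of $q$.
Choose disjoint sets $J,J'\subset[k]$ with $|J|=j$ and $|J'|=l$ such that $J'$ contains the indices of all of these sets.
Put
\[
u=\prod_{i\in J}p_i,\qquad v=x\prod_{i\in J'}p_i,\qquad w=\prod_{i\notin J\cup J'}p_i .
\]
Condition on $w$.
Then $\gcd(w,q)=1$ and $y^{k-j-l}\leqslant w\leqslant2y^{k-j-l}$.

Let $\delta=y^{-l-6}$.
We claim that $\|\alpha w(u-u')\|\geqslant\delta$ for any two distinct values $u,u'$ of the first product.
Put $h=|u-u'|$, so that $0<h\leqslant y^j<R$.
By \eqref{eq:R},
\[
|\beta|wh\leqslant\frac{R}{qT}\cdot2y^{k-l}=\frac{2R}{q\,y^{l+6}}\leqslant\frac1{2q}.
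\]
If $q\nmid h$, then $q\nmid bwh$, and hence $\|\alpha wh\|\geqslant1/(2q)\geqslant1/(2R)\geqslant\delta$.
If $q\mid h$, then $q\leqslant h<R$, which forces $R=Tq|\beta|$.
In this case,
\[
\|\alpha wh\|=|\beta|wh\geqslant|\beta|wq=\frac{Rw}{T}\geqslant\frac{R}{y^{j+l+6}}\geqslant\delta .
\]
This proves the claim.

The random variable $u$ is uniform on a set of at least $y^{9j/10}$ integers, and $v\leqslant2y^{l+6}$.
Next we bound the number of representations of an integer in the form $x\prod_{i\in J'}p_i$.
Fix one representation, and let $e_i$ be the number of primes of $\mathcal P_i$ that divide its $x$.
Then $\sum_ie_i\leqslant6$.
In any representation of the same integer, there are at most $1+e_i$ choices for $p_i$, and the primes determine $x$.
So there are at most $\prod_i(1+e_i)\leqslant2^6$ representations.
Writing $b_m$ for the probability that $v=m$, we obtain
\[
\sum_mb_m^2\leqslant\max_mb_m\leqslant64\,y^{-6-9l/10}.
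\]
The Cauchy--Schwarz inequality and Lemma~\ref{lem:sieve} now give
\[
\big|\mathbb E_{u,v}\,e(\alpha wuv)\big|^2\leqslant y^{-9j/10}\cdot3y^{l+6}\cdot64\,y^{-6-9l/10}=192\,y^{(l-9j)/10}.
\]
Since $\rho>5$, we have $l-9j\leqslant(\rho+1)-9(\rho/2-1)=10-7\rho/2\leqslant-3\rho/2$.
The right-hand side is therefore at most $192R^{-3/20}\leqslant R^{-1/10}$.
Taking square roots and averaging over $w$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
By Lemmas~\ref{lem:major} and~\ref{lem:minor}, we have $|S(\alpha)|\leqslant\max(R(\alpha),y)^{-1/20}$ for every $\alpha=a/2^r$ with $0<a<2^r$.

Let $R_0\geqslant1$.
If $R(\alpha)\leqslant R_0$, then, for some $q\leqslant R_0$, the point $\alpha\in\mathbb R/\mathbb Z$ lies in one of $q$ arcs of length $2R_0/(qT)$.
As $2^r\leqslant T$, these arcs together contain at most $2R_0+q\leqslant3R_0$ multiples of $2^{-r}$.
So at most $3R_0^2$ values of $a$ satisfy $R(a/2^r)\leqslant R_0$.
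Grouping the values of $a$ according to the integer $i\geqslant0$ with $2^iy\leqslant\max(R,y)<2^{i+1}y$, we get
\[
\sum_{0<a<2^r}|S(a/2^r)|^{60}\leqslant\sum_{i\geqslant0}3(2^{i+1}y)^2(2^iy)^{-3}=\frac{24}{y}<1 .
\]
The probability that a sum of $60$ independent copies of $xP$ is congruent to a given integer $n$ modulo $2^r$ is thus
\[
2^{-r}\sum_{a=0}^{2^r-1}S(a/2^r)^{60}\,e(-an/2^r)\geqslant2^{-r}(1-24/y)>0.\qedhere
\]
\end{proof}

\section{Hadamard matrices, weighing matrices, and designs}\label{sec:main}

\subsection{Codes of polylogarithmic order}

We can now prove our main result.
Theorem~\ref{thm:intro} follows from it by Lemma~\ref{lem:basic}(1).

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, we have $\nu(n)\leqslant(\log_2n)^{250}$.
\end{theorem}
\begin{proof}
Throughout the proof, $n$ is sufficiently large and implied constants are absolute.
Put $L=\lceil\log_2n\rceil$ and let $M$ be the least power of $4$ with $M\geqslant(L+1)^2$.
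Set
\[
N=M/2,\qquad Q=2N^2 .
\]
Then $N<2(L+1)^2$ and $Q\asymp L^4$.
Fix an integer $a\geqslant\max(a_0,30)$, where $a_0$ is as in Lemma~\ref{lem:linnik}.
Since $Q^{8a}$ is bounded by a fixed power of $N$, Corollary~\ref{cor:small} shows that
\begin{equation}\label{eq:small}
\text{an $(N,m)$-code exists for every positive integer }m\leqslant Q^{8a}.
\end{equation}

First we choose the primes.
Apply Lemma~\ref{lem:linnik} with $x=Q^a$.
Each prime contributes at most $a\log Q$ to the sum, and the higher prime powers contribute $O(Q^{a/2}\log Q)$ in total.
Hence $[Q^{a-3},Q^a]$ contains at least $Q^{a-2}$ primes congruent to $1$ modulo $Q$.
This interval is covered by $O(L\log Q)$ intervals $[y,2^{1/L}y]$ with $y\in[Q^{a-3},Q^a]$ an integer.
Since $L^2\log Q=o(Q)$, one of them contains at least $LQ^{a-3}$ of these primes.
Fix the corresponding $y$, and take from these primes disjoint sets $\mathcal P_1,\dots,\mathcal P_L$, each of cardinality $Q^{a-3}\geqslant y^{9/10}$.

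Next we decompose the length.
Write $n=\varepsilon+2n'$ with $\varepsilon\in\{0,1\}$, and let $k$ be the largest integer such that $120y^{k+6}\leqslant n'$.
As $y$ is bounded by a fixed power of $L$, we have $22\leqslant k\leqslant L$.
Apply Theorem~\ref{thm:add} to $\mathcal P_1,\dots,\mathcal P_k$.
Each of its $60$ summands is at most $2y^{k+6}$, so their sum is at most $n'$.
Therefore
\[
n'=2^rx_0+\sum_{i=1}^{60}x_i\Pi_i ,
\]
where each $\Pi_i$ is a product of one prime from each of $\mathcal P_1,\dots,\mathcal P_k$, where $1\leqslant x_i\leqslant y^6$ for $i\in[60]$, and where $0\leqslant x_0\leqslant n'/y^k<120y^7\leqslant y^8$.

Finally, we build the code.
Each prime factor of $\Pi_i$ has the form $1+2N^2m$ with $1\leqslant m\leqslant Q^a$, and $k\leqslant L\leqslant\sqrt M-1$.
By \eqref{eq:small} and Theorem~\ref{thm:prod}, there is a $(4N,\Pi_i)$-code.
Since $y^8\leqslant Q^{8a}$, we can use \eqref{eq:small} and Lemma~\ref{lem:basic} to obtain a $(4N^2,x_i\Pi_i)$-code for each $i\in[60]$.
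In the same way, we obtain a $(4N^2,2^rx_0)$-code if $x_0\neq0$.
Applying Theorem~\ref{thm:sum} to these $60$ or $61$ codes yields
\[
\nu(n)\leqslant(8N^2)^{62}\leqslant32^{62}(L+1)^{248}\leqslant(\log_2n)^{250}.\qedhere
\]
\end{proof}

\subsection{Weighing matrices and designs}

An \textbf{orthogonal design} $\operatorname{OD}(n;w_1,\dots,w_s)$ is an $n\times n$ matrix $D$ with entries in $\{0,\pm x_1,\dots,\pm x_s\}$, where the $x_i$ are commuting variables, such that $DD^\tp=(w_1x_1^2+\dots+w_sx_s^2)I$.
Ghaderpour and Kharaghani~\cite{GK} showed that the designs in the next corollary exist when $t$ is large enough, with a threshold logarithmic in the $v_i$.

\begin{corollary}\label{cor:od}
Let $v$ be sufficiently large, and let $v=v_1+\dots+v_s$ with each $v_i$ a positive integer.
Then there exists an $\operatorname{OD}(2^tv;2^tv_1,\dots,2^tv_s)$ for every integer $t\geqslant251(s+1)\log_2\log_2v$.
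In particular, a $W(2^tv,2^tw)$ exists for all integers $1\leqslant w\leqslant v$ and $t\geqslant753\log_2\log_2v$.
\end{corollary}
\begin{proof}
Let $N$ be the largest power of $2$ not exceeding $(\log_2v)^{250}$.
The finitely many lengths not covered by Theorem~\ref{thm:main} have bounded $\nu$, so an $(N,v_i)$-code exists for each $i$.
Apply Lemma~\ref{lem:anti} with $\varepsilon=0$ and form
\[
z^{v-1/2}(x_1D_1+\dots+x_sD_s)=\sum_{j=0}^{2v-1}G_jz^j .
\]
If $S$ is the cyclic permutation matrix of order $2v$, then $\sum_jG_j\otimes S^j$ is an $\operatorname{OD}(2Kv;2Kv_1,\dots,2Kv_s)$ with $K=(2N)^{s+1}$.
We have $\log_2(2K)\leqslant251(s+1)\log_2\log_2v$, and Kronecker products with $H_2$ give all larger exponents.
For the last assertion with $w<v$, take $(v_1,v_2)=(w,v-w)$ and set $x_1=1$ and $x_2=0$.
The case $w=v$ is Theorem~\ref{thm:intro}.
\end{proof}

We end with the consequences for block designs.
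A Hadamard matrix is \textbf{graphical} if it is symmetric with constant diagonal.

\begin{corollary}\label{cor:designs}
Let $v$ be sufficiently large and let $h=2^tv$, where $t\geqslant250\log_2\log_2v$ is an integer.
Then there exist
\begin{itemize}
\item a $3$-$(h,h/2,h/4-1)$ design and a symmetric $2$-$(h-1,h/2-1,h/4-1)$ design;
\item a graphical Hadamard matrix of order $h^2$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $H$ be a Hadamard matrix of order $h$, as given by Theorem~\ref{thm:intro}.
The first two objects are the usual Hadamard designs of $H$.
For the third, we use the construction of Goethals and Seidel~\cite{GoS}: the matrix with $((i,j),(k,l))$-entry $H_{il}H_{kj}$ is symmetric, has all diagonal entries equal to $1$, and has orthogonal rows.
\end{proof}

Graphical Hadamard matrices are the input to~\cite[Example~2.8]{GS}, so the $2$-designs of block sizes three and four constructed there exist on $h^2$ points.

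\section{Concluding remarks and open problems}\label{sec:open}

The order of the code in Theorem~\ref{thm:prod} grows with the number of factors, because each factor needs its own unbiased basis.
This is what limits our proof to $t=O(\log\log v)$.
Any improvement would be a further step towards Question~\ref{q:had}.

\begin{question}
Is $t(v)=o(\log\log v)$? Is $\nu(n)$ bounded?
\end{question}

In Lemma~\ref{lem:anti}, the matrices $C_i$ satisfy $C_i^*=C_i$, but this symmetry is lost on multiplication by $W$.
A version of the lemma that keeps enough symmetry to produce skew matrices would bear directly on the first open problem of~\cite{GS}.

\begin{question}
Is there a constant $C$ such that, for every $v\geqslant3$, a skew-symmetric conference matrix of order $2^tv$ exists for some $t\leqslant C\log_2\log_2v$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BS} A.~Balog and A.~S\'ark\"ozy, On sums of integers having small prime factors I, \emph{Studia Sci. Math. Hungar.} 19 (1984), 35--47.

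\bibitem{Craigen} R.~Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard matrices, \emph{J. Combin. Theory Ser. A} 71 (1995), 241--254.

\bibitem{CHK} R.~Craigen, W.~H.~Holzmann, and H.~Kharaghani, On the asymptotic existence of complex Hadamard matrices, \emph{J. Combin. Des.} 5 (1997), 319--327.

\bibitem{dL} W.~de Launey, On the asymptotic existence of Hadamard matrices, \emph{J. Combin. Theory Ser. A} 116 (2009), 1002--1008.

\bibitem{DJM} V.~S.~Dimitrov, G.~A.~Jullien, and W.~C.~Miller, An algorithm for modular exponentiation, \emph{Inform. Process. Lett.} 66 (1998), 155--159.

\bibitem{DJ} C.~Du and Y.~Jiang, Golay complementary sequences of arbitrary length and asymptotic existence of Hadamard matrices, arXiv preprint (2024).

\bibitem{GK} E.~Ghaderpour and H.~Kharaghani, The asymptotic existence of orthogonal designs, \emph{Australas. J. Combin.} 58 (2014), 333--346.

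\bibitem{GoS} J.~M.~Goethals and J.~J.~Seidel, Strongly regular graphs derived from combinatorial designs, \emph{Canad. J. Math.} 22 (1970), 597--614.

\bibitem{GS} G.~Greaves and S.~Suda, Constructions of $t$-designs from weighing matrices and association schemes, arXiv preprint (2024).

\bibitem{Harper} A.~J.~Harper, Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers, \emph{Compos. Math.} 152 (2016), 1121--1158.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Liv} I.~Livinskyi, \emph{Asymptotic existence of Hadamard matrices}, M.Sc. thesis, University of Manitoba, 2012.

\bibitem{Seberry} J.~Seberry Wallis, On the existence of Hadamard matrices, \emph{J. Combin. Theory Ser. A} 21 (1976), 188--195.

\bibitem{SH} N.~Suehiro and M.~Hatori, $N$-shift cross-orthogonal sequences, \emph{IEEE Trans. Inform. Theory} 34 (1988), 143--146.

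\bibitem{Turyn} R.~J.~Turyn, Hadamard matrices, Baumert--Hall units, four-symbol sequences, pulse compression, and surface wave encodings, \emph{J. Combin. Theory Ser. A} 16 (1974), 313--333.

\bibitem{WB} P.~Wocjan and T.~Beth, New construction of mutually unbiased bases in square dimensions, \emph{Quantum Inf. Comput.} 5 (2005), 93--101.

\end{thebibliography}

\end{document}
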